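# Compact routing with stretch 2k and distance oracles with stretch k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weighted undirected graph has a labeled routing scheme with worst-case stretch $2k$, no handshaking, and $\tilde O(n^{1/k})$ words at every vertex. The best previous stretch was about $3.42k$. Under Erdős's girth conjecture, our table size is optimal for its stretch. The same idea gives, for every $k$, a stretch-$k$ distance oracle of size $\tilde O(m+n^{1+1/k})$ and query time $\tilde O(\frac mn n^{1/k})$. For integer weights, this settles a problem of Kadria and Roditty. We also improve the approximation ratio for $n$-pairs shortest paths in $\tilde O(mn^{1/k})$ time from $1.2k+O(1)$ to $1.096k+O(\sqrt k)$.

## 1. Introduction

Graphs are connected and undirected, with $n$ vertices, $m$ edges and positive weights. The integer $k$ satisfies $2\le k\le\log n$. A word holds a vertex name, a port number or a distance.

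The Thorup–Zwick hierarchy [16] gives stretch $2k-1$ with overhead $\tilde O(n^{1/k})$. Dalirrooyfard, Jin, Vassilevska Williams and Wein [7] asked whether the stretch can be halved to $k$ for $n$ given pairs, in $\tilde O(mn^{1/k})$ time. Two related problems also ask to recover a factor of two from this hierarchy: routing without handshaking, and distance oracles for sparse graphs. We recover it in both.

### Compact routing

A labeled routing scheme gives each vertex a table and a short label. The source knows only its own table and the destination's label. Each vertex forwards the packet using its table and a short rewritable header. Port numbers are fixed by an adversary.

With $\tilde O(n^{1/k})$ words at every vertex, Thorup and Zwick [15] obtained stretch $4k-5$, and stretch $2k-1$ if the endpoints first perform a handshake. Whether the handshake is needed has been open since 2001. Later bounds are listed below; some have an additional logarithmic dependence on the aspect ratio.

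| Source | Stretch | Table bound holds |
|---|---|---|
| Chechik [3] | $\approx3.68k$ | at every vertex |
| Roditty, Tov [14] | $4k-7+\epsilon$ | at every vertex |
| Kadria, Roditty [9] | $\approx2.64k$ | on average |
| Chechik, Kadria, Lifshitz, Roditty [5] | $\approx(1+\epsilon)3.42k+O(1)$ | at every vertex |
| [5], unweighted graphs | $\approx3.05k+1$ | at every vertex |
| [5] | $\approx2.47k-1.47$ | on average |
| [5] | $2k-1$ in expectation | on average |
| **Theorem 1** | $2k$ | **at every vertex** |

**Theorem 1.** Every graph has a labeled routing scheme that routes every pair with stretch at most $2k$. Every table has $O(k^4n^{1/k}\log^2n)$ words. Labels have $O(k\log n)$ words, and headers have $O(k\log n+k^3\log k)$ words. Routing is deterministic, and the tables can be built in expected polynomial time.

Under the girth conjecture, any stretch below $2k+1$ requires tables of size $\tilde\Omega(n^{1/k})$ [15]. The table size in Theorem 1 is therefore optimal up to polylogarithmic factors. The stretch is one more than with handshaking.

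### Distance oracles

In Theorems 2 and 3, weights are integers in $[1,W]$ and $\tilde O$ hides factors polynomial in $\log(nW)$. The guarantees hold with high probability for all pairs.

For sparse graphs with space $\tilde O(n^{1+1/k})$ and query time $\tilde O(n^{1/k})$, the stretch has gone from $2k-2$ [7] to $2k-5$ [10] to $\frac65k+7$ [6]. Kadria and Roditty [10, Problem 1] asked for which $k$ one can achieve stretch $k$ with space $\tilde O(m+n^{1+1/k})$ and query time $\tilde O(\frac mn n^{1/k})$. This was known for $k\le5$.

**Theorem 2.** For every integer $T\ge1$ there is a stretch-$k$ oracle with query time $\tilde O(T)$ and size $\tilde O(m+mn^{2/k}/T)$, plus $\tilde O(n^{1+1/k})$ if $k$ is odd. It is built in $\tilde O(mn^{2/k})$ time.

Taking $T=\lceil\frac mn n^{1/k}\rceil$ answers their question for every $k$. Taking $k=2j$ and $T=\lceil n^{1/j}\rceil$ gives stretch $2j$ in **near-linear space**. The near-linear-space oracle of [2] has stretch about $4j$ at that query time.

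### The $n$-pairs problem

The best known ratio in $\tilde O(mn^{1/k})$ time is $\frac65k+7$ [6]. For unweighted graphs, [6] also obtains estimates at most $kd+k-1$ with an extra $\tilde O(n^{1+2/k})$ term in the time.

**Theorem 3.** An oracle with stretch $1.096k+O(\sqrt k)$ and query time $\tilde O(n^{1/k})$ can be built in $\tilde O(mn^{1/k})$ time. Hence any $O(m)$ given pairs can be answered with this stretch in $\tilde O(mn^{1/k})$ time.

This improves on [6] for large $k$. It does not reach the ratio $k$ asked for in [7], which remains open.

### The idea

In Theorems 1 and 2, a vertex needs a bunch larger than it can store, so it borrows one from a nearby *helper*. Choosing the nearest helper loses a constant factor at every level. We instead rank helpers by their distance **minus their height** in the hierarchy. The distance to the helper then cancels in the recurrence for the heights.

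## 2. Preliminaries

A hierarchy is a sequence $V=A_0\supseteq A_1\supseteq\dots\supseteq A_r\ne\emptyset$, with $A_{r+1}=\emptyset$. The *height* of $v$ at level $i$ is $h_i(v)=d(v,A_i)$. The *pivot* $p_i(v)$ is the nearest vertex of $A_i$, with ties broken by name. The *bunch* of $v$ consists of the sets
$$B_i(v)=\{c\in A_i:d(v,c)<h_{i+1}(v)\},\qquad 0\le i\le r.$$
The functions $h_0,\dots,h_r$ are 1-Lipschitz, and $B_r(v)=A_r$. When levels are sampled, we add one fixed vertex to $A_1,\dots,A_r$ to keep them nonempty.

Call a family of sets $X(v)$ *closed* if $u\in X(v)$ implies $u\in X(z)$ for every $z$ on any shortest $v$–$u$ path. Bunches are closed, by the Lipschitz property.

For any fixed function $f$, the sets of the first $b$ vertices in the order of $d(v,u)+f(u)$, with ties broken by name, are also closed. Indeed, a vertex that precedes $u$ at $z$ also precedes it at $v$, by the triangle inequality. In particular, pivots are closed.

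## 3. Routing: proof of Theorem 1

Put $N=n^{1/k}$, $\varepsilon=1/(4k^3)$ and $b=\lceil CN\ln n\rceil$ for a large constant $C$. If $b>n$, use full shortest-path tables. We use two published results.

* **Tree routing** [8, 15]. The vertices of a tree with fixed ports can be given addresses of $O(\log^2n)$ bits so that the next port on the tree path is determined by the current and destination addresses.
* **Small clusters** [15]. One can find $O((n/N)\log n)$ vertices such that, if $A_1$ contains them, every set $C(s)=\{t:d(s,t)<h_1(t)\}$ has at most $4N$ elements.

### 3.1 Tables and labels

**Levels.** Let $A_1$ be the set just described, together with a sample of $V$ at rate $1/N$. Obtain $A_2,\dots,A_{k-1}$ by repeated sampling at rate $1/N$, and let $A_k=\emptyset$. For $i\le k-3$, define the *double bunch*
$$B_i^+(v)=\{c\in A_i:d(v,c)<h_{i+2}(v)\}.$$
Scan $A_i$ in order of distance from $v$. Each vertex independently survives one more level with probability at least $1/N$, and two more with probability at least $1/N^2$. So with high probability $|B_i(v)|=O(N\log n)$ and $|B_i^+(v)|=O(N^2\log n)$. The top level also has size $O(N\log n)$.

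**Vicinities.** Let $U(v)$ be the $b$ vertices nearest to $v$. For $1\le j<k$ and $\Lambda$ an integer power of $1+\varepsilon$, let $U_{j,\Lambda}(v)$ be the first $b$ vertices $u$ in the order of the *penalized distance*
$$d(v,u)+\max\{0,\Lambda-h_j(u)\}.$$
The *radius* of a vicinity is the largest distance, or penalized distance, of a member.

Vertex $v$ stores $U(v)$. It stores $U_{j,\Lambda}(v)$ whenever $\Lambda/4\le h_j(v)\le4\Lambda$. This is $O(k/\varepsilon)$ vicinities in all. It also stores their radii, and its own heights, pivots and bunch.

**Colors.** As in [1, 14], color the vertices independently and uniformly with $\lceil N\rceil$ colors. With high probability, every stored vicinity contains every color, and every double bunch has $O(N\log n)$ vertices of each color. We repeat the construction until all these size and color properties hold. Colors are stored along with names.

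**Trees.** Say that $v$ *lists* $u$ if $u$ is a pivot of $v$, lies in its bunch, or lies in one of its stored vicinities. Fix a shortest-path tree rooted at each $u$. Let $T_u$ be its largest subtree that contains $u$ and only vertices that list $u$.

Each vertex stores its address and parent port in every tree that contains it. If $t\in C(s)$, then $s\in B_0(t)$, so $t\in T_s$. In that case $s$ stores the address of $t$ in $T_s$.

**Labels.** The label of $t$ contains its name and, for each $i<k$, the pivot $p_i(t)$, its color, the height $t_i:=h_i(t)$, and the address of $t$ in $T_{p_i(t)}$.

**The basic route** is that of [15]. Write $d=d(s,t)$, and let $\ell\le k-1$ be least with $p_\ell(t)\in B_\ell(s)$. For $i<\ell$ we have $h_{i+1}(s)\le d(s,p_i(t))\le d+t_i$. Hence
$$t_{i+1}-t_i\le2d\qquad(i<\ell).\tag{1}$$
Routing in $T_{p_\ell(t)}$ costs at most $d+2t_\ell\le4kd$.

### 3.2 Routing from a helper

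Say that $u$ *serves* $(i,c)$ if $i\le k-3$, $c\in A_i$, the vertices $u$ and $c$ have the same color, and
$$(1+\varepsilon)\,d(u,c)<h_{i+2}(u).$$
Each vertex serves $O(kN\log n)$ pairs. The vertices between $u$ and $c$ need not know about $c$. We handle this by adapting the waypoint technique of Roditty and Tov [14].

**Lemma 4.** By storing $O(k\log n+\varepsilon^{-1}\log(k/\varepsilon))$ words for each served pair, we can route from any $u$ that serves $(i,c)$ to $c$ at cost at most $(1+\varepsilon)d(u,c)$.

*Proof.* Assume $u\ne c$, and fix a shortest $u$–$c$ path $P$. Let $\varrho(x)>0$ be the radius of $U(x)$. Define waypoints $x_0=u,x_1,\dots$ on $P$ as follows.

* If $c\in U(x_j)$, put $x_{j+1}=c$.
* Otherwise, let $x_{j+1}$ be the first later vertex of $P$ outside $U(x_j)$. Then $d(x_j,x_{j+1})\ge\varrho(x_j)$.

In both cases, $O(1)$ words specify a shortest route from $x_j$ to $x_{j+1}$: a member of $U(x_j)$, followed by at most one port.

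Stop at the first waypoint $x$ such that $x=c$ or $\varrho(x)\le\frac\varepsilon4d(u,x)$. Put $L=d(u,x)>0$. Every step except possibly the last multiplies the distance from $u$ by at least $1+\varepsilon/4$. Let $x_a$ be the last waypoint with $d(u,x_a)\le\varepsilon L/(16k)$. Only $O(\varepsilon^{-1}\log(k/\varepsilon))$ steps follow it.

The *itinerary* stored at $u$ consists of the label of $x_a$ and these remaining steps. It is copied into the header. The packet takes the basic route to $x_a$ and then follows the steps. It reaches $x$ at cost at most $(1+\varepsilon/4)L$. If $x=c$, we are done.

Otherwise the packet moves on to a vertex $u'\in U(x)$ with the color of $c$. The total cost $\kappa$ from $u$ to $u'$ is at most $(1+\varepsilon/2)L$. Also $d(u,c)-d(u',c)\ge(1-\varepsilon/4)L$. Therefore
$$\kappa\le(1+\varepsilon)\bigl(d(u,c)-d(u',c)\bigr).\tag{2}$$
It follows that $h_{i+2}(u')\ge h_{i+2}(u)-\kappa>(1+\varepsilon)d(u',c)$. So $u'$ also serves $(i,c)$, and we continue with its itinerary. The distance to $c$ strictly decreases, and the costs in (2) telescope. ∎

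This completes the tables, and their size is as stated in Theorem 1.

### 3.3 What the source can infer

If $s\in T_t$ or $t\in C(s)$, the source routes along a shortest path. Assume from now on that neither holds. Then $t_1\le d$.

For $2\le j\le\ell$, the source computes a number $D_j$.

* If $|h_j(s)-t_j|\ge t_j/2$, put $D_j=t_j/2$.
* Otherwise, let $\Lambda_j$ be the largest power of $1+\varepsilon$ not exceeding $t_j$. The vicinity $U_{j,\Lambda_j}(s)$ is stored at $s$. Let $D_j$ be the smaller of its radius and $t_j/2$.

**Lemma 5.** We have $D_j\le d$. Moreover, if $D_j<t_j/2$, then every $u\in U_{j,\Lambda_j}(s)$ satisfies
$$s\in T_u,\qquad d(s,u)\le D_j,\qquad h_j(u)\ge\Lambda_j+d(s,u)-D_j.$$

*Proof.* In the first case of the definition, $D_j\le d$ because $h_j$ is 1-Lipschitz.

In the second case, suppose $d<D_j$. The penalty of $t$ is zero, so $t\in U_{j,\Lambda_j}(s)$. Every $z$ on a shortest $s$–$t$ path has $|h_j(z)-t_j|<t_j/2$. Thus $z$ stores $U_{j,\Lambda_j}(z)$, which contains $t$ by closure. This gives $s\in T_t$, a contradiction.

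Now let $D_j<t_j/2$. Then $D_j$ is the radius of the vicinity, which gives both inequalities. Every $z$ on a shortest $s$–$u$ path satisfies
$$\Lambda_j/4\le\Lambda_j-D_j\le h_j(u)-d(s,u)\le h_j(z)\le h_j(s)+D_j<2t_j\le4\Lambda_j.$$
So $z$ stores $U_{j,\Lambda_j}(z)$ and lists $u$. Hence $s\in T_u$. ∎

Let $D$ be the maximum of $t_1$, the numbers $(t_{i+1}-t_i)/2$ for $i<\ell$, and the numbers $D_j$. The source knows $D$. By (1) and Lemma 5,
$$D\le d.$$

### 3.4 Choosing one level

The source can afford only one trip to a helper. The next lemma finds a level for which that trip is safe whether or not the helper serves the pivot. Put
$$\lambda=k-\tfrac12,\qquad\gamma=\frac1{2k-2},\qquad R=t_\ell/\lambda.$$
Note that $(k-1)(1+\gamma)=\lambda$ and $2\gamma\lambda=1+\gamma$.

**Lemma 6.** If $D<R$, then some $0\le i\le\ell-2$ satisfies
$$t_i\le\lambda D-(1+3\gamma)R\qquad\text{and}\qquad t_{i+2}-t_i\ge D+(1+2\gamma)R.\tag{3}$$

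*Proof.* Scale so that $R=1$. Write $D=1-\delta$ with $\delta>0$, and put $g=1-\delta/2+\gamma$. The second condition in (3) reads $t_{i+2}-t_i\ge2g$.

Suppose no $i$ works. Let $a$ be least with $t_a>\lambda D-1-3\gamma$. It exists because $t_\ell=\lambda$. Since $t_0=0$ and $t_1\le D\le g$, induction in steps of two gives
$$t_j\le jg\qquad\text{for all }j\le\min(a+1,\ell).$$
We have $(k-1)g=\lambda-(k-1)\delta/2<t_\ell$. Thus $a+1<\ell$, and $q:=k-2-a$ is at least $1$.

Consecutive heights up to level $\ell$ differ by at most $2D$. So $\lambda=t_\ell\le(a+1)g+2Dq$, which rearranges to
$$(k-1)\delta/2\le q(2D-g).$$
Also $\lambda D-1-3\gamma<t_a\le ag$, which rearranges to
$$(q+1)g<1+3\gamma+k\delta/2.$$
Combining these inequalities gives
$$2q(g-D)<1+3\gamma+\delta/2-g=\delta+2\gamma=2(g-D).$$
Hence $q<1$, a contradiction. ∎

### 3.5 The route and its stretch

If $D\ge R$, use the basic route. It costs at most $d+2\lambda R\le2kd$.

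Otherwise, take $i$ from Lemma 6, and put $j=i+2$ and $c=p_i(t)$. By (3), $t_j>2D\ge2D_j$, so the second part of Lemma 5 applies. Send the packet to a vertex $u\in U_{j,\Lambda_j}(s)$ with the color of $c$. The header carries the label of $t$ and the address of $s$ in $T_u$.

Write $w=d(s,u)$, so that $w\le D<R$. By (3),
$$w+t_i\le\lambda D-3\gamma R\le(\lambda-3\gamma)D.\tag{4}$$
Also $d(u,c)\le w+d+t_i$.

**Case 1: $u$ serves $(i,c)$.** Route to $c$ by Lemma 4, and then to $t$ in $T_c$. By (4), the total cost is at most
$$w+(1+\varepsilon)(w+d+t_i)+t_i\le(1+\varepsilon)(2k-6\gamma)d\le2kd.$$

**Case 2: $u$ does not serve $(i,c)$.** Return to $s$ in $T_u$ and use the basic route. The total cost is at most $d+2(\lambda+1)R$.

In this case $d$ must be large. By Lemma 5 and $\Lambda_j\ge t_j-\varepsilon\lambda R$,
$$(1+\varepsilon)(w+d+t_i)\ge h_j(u)\ge t_j-\varepsilon\lambda R+w-D.$$
The term $w$ on the right cancels against the left. Using (3) and $w+t_i\le\lambda R$, we obtain
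$$(1+\varepsilon)d\ge(1+2\gamma-2\varepsilon\lambda)R.$$
Multiply by $\lambda$. Since $\varepsilon(2\lambda^2+\lambda+1)\le2k^2\varepsilon\le\gamma$,
$$(1+\varepsilon)\lambda d\ge(\lambda+1+\gamma-2\varepsilon\lambda^2)R\ge(1+\varepsilon)(\lambda+1)R.$$
The total cost is therefore at most $d+2\lambda d=2kd$.

The header holds one label, one return address, one itinerary and $O(1)$ further words. This proves Theorem 1. ∎

## 4. The oracle: proof of Theorem 2

Put $a=\lfloor k/2\rfloor$ and $r=\lceil k/2\rceil-1$. Then $a+r=k-1$, and $a-r$ is $1$ for even $k$ and $0$ for odd $k$.

Sample a hierarchy $A_0,\dots,A_r$ at rate $n^{-2/k}$. Its bunches have size $\tilde O(n^{2/k})$, and they can be computed with their distances in $\tilde O(mn^{2/k})$ time [16]. Store all pivots and heights. If $k$ is odd, then $|A_r|=\tilde O(n^{1/k})$, and we also store all distances to $A_r$.

Replace each vertex by a zero-weight path of copies, one for each incident edge. Store the resulting graph, which has $2m$ vertices and maximum degree $3$. Copies inherit heights, pivots and bunches. We may assume $T\le2m$.

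**Searches.** As in [2, 10], a query searches locally from both endpoints. What is new is the order of the search. For $\Lambda>0$, put
$$g_i=\min(h_i,\Lambda),\qquad\Phi=g_1+\dots+g_r.$$
Give an arc $(x,y)$ of weight $\omega$ the reduced cost $a\omega+\Phi(x)-\Phi(y)$. This is nonnegative because $\Phi$ is $r$-Lipschitz. Shortest paths are unchanged.

Run Dijkstra's algorithm from $v$ with these costs and a fixed tie-breaking rule, until $T$ vertices are settled. Call this set $S(v)$. Then
$$a\,d(v,u)-\Phi(u)\le a\,d(v,x)-\Phi(x)\qquad\text{for }u\in S(v),\ x\notin S(v).\tag{5}$$
The search *reaches* the $O(T)$ vertices in or adjacent to $S(v)$. For each reached vertex $x$, it finds a path from $v$ of original length $\hat d(v,x)$. This length equals $d(v,x)$ if $x$ is settled, or if its predecessor on some shortest path is settled.

**Helpers.** We use only the values $\Lambda=((k-1)D+1)/2$ for integers $0\le D\le nW$. Make each copy a helper with probability $\min(1,C\log(nW)/T)$. With high probability, every $S(v)$ contains a helper for every such $\Lambda$. Only helpers keep their bunches, in hash tables. This gives the claimed size.

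**A test with parameter $\Lambda$.** Search from $s$ and from $t$, and pick a helper $u\in S(s)$. Return the minimum of the following candidates, and of those obtained by exchanging $s$ and $t$.

1. $\hat d(s,x)+\hat d(t,x)$, for every $x$ reached by both searches.
2. $d(s,u)+d(u,p_i(y))+h_i(y)+\hat d(t,y)$, for every $y$ reached from $t$ and every $i$ with $p_i(y)\in B_i(u)$.
3. If $k$ is odd, $d(s,p_r(y))+d(p_r(y),t)$, for every $y$ reached from $t$.

Each candidate is the length of an $s$–$t$ walk. A test takes $\tilde O(T)$ time.

**Lemma 7.** Let $d=d(s,t)$. If $2\Lambda>(k-1)d$, the test returns less than $d+2\Lambda$.

*Proof.* Suppose every candidate is at least $d+2\Lambda$. On a shortest $s$–$t$ path, let $x$ be the first vertex outside $S(s)$, and let $y$ be the last vertex outside $S(t)$. If either does not exist, or if $x$ comes after $y$, then a candidate of type 1 equals $d$. So the order on the path is $s,x,y,t$, possibly with $x=y$. The values $\hat d(s,x)$ and $\hat d(t,y)$ are exact.

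If $p_i(y)\in B_i(u)$, the corresponding candidate of type 2 is at most $d+2(d(s,u)+h_i(y))$. Hence
$$p_i(y)\in B_i(u)\ \Longrightarrow\ g_i(y)+d(s,u)\ge\Lambda.\tag{6}$$
We claim that
$$g_{i+1}(u)\le g_i(y)+d(s,u)+d(s,y)\qquad(0\le i<r).\tag{7}$$
This is immediate if $g_i(y)+d(s,u)\ge\Lambda$. Otherwise $g_i(y)=h_i(y)$, and (6) shows that $p_i(y)\notin B_i(u)$. Then $h_{i+1}(u)\le d(u,p_i(y))$, and (7) follows from the triangle inequality.

At the top level,
$$\Lambda\le g_r(y)+(a-r)\,d(s,u).\tag{8}$$
For even $k$ this is (6), because $B_r(u)=A_r$. For odd $k$ it holds because the candidate of type 3 is at most $d+2h_r(y)$.

Add (8) to all the inequalities (7). Since $g_0=0$,
$$\Lambda+\Phi(u)\le\Phi(y)+a\,d(s,u)+r\,d(s,y).$$
By (5) we may replace $u$ by $x$, which gives
$$\Lambda\le\Phi(y)-\Phi(x)+a\,d(s,x)+r\,d(s,y).$$
Symmetrically,
$$\Lambda\le\Phi(x)-\Phi(y)+a\,d(t,y)+r\,d(t,x).$$
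The potentials cancel in the sum. With $z=d(x,y)$, we get
$$2\Lambda\le a(d-z)+r(d+z)\le(k-1)d,$$
a contradiction. ∎

**The query.** Say that an integer $D$ *passes* if the test with $2\Lambda=(k-1)D+1$ returns at most $kD$. By Lemma 7 and integrality, every $D\ge d$ passes. For $s\ne t$, the value $D=0$ fails.

Binary search in $[0,nW]$, keeping a failing lower end and a passing upper end. It finds a passing $D$ such that $D-1$ fails. Then $D\le d$, so the value returned for $D$ is at most $kd$. This proves Theorem 2. ∎

## 5. Fast preprocessing: proof of Theorem 3

We use a table of pairs of centers, as in [4, 6, 11]. In place of the hierarchy we use exponential shifts [13]. Put $N=n^{1/k}$. We regard edges as line segments and use real arithmetic.

### 5.1 Random rankings

A *ranking of rate* $\beta$ is given by independent $\mathrm{Exp}(1)$ variables $E_c$, one for each vertex $c$. At a point $x$, the vertices are ordered by $E_ce^{\beta d(x,c)}$. Let $\mathrm{rk}_x(c)$ be the position of $c$, and let $\pi(x)$ be the first vertex. Put $Z_x(\beta)=\sum_ce^{-\beta d(x,c)}$. Then $\Pr[\pi(x)=c]=e^{-\beta d(x,c)}/Z_x$.

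The rank of $c$ does not increase along a shortest path towards $c$. So the first $L$ vertices at every vertex, with their distances, can be found in $\tilde O(mL)$ time. Run Dijkstra's algorithm with source offsets $\beta^{-1}\ln E_c$, and let each vertex accept its first $L$ distinct sources.

The next lemma is a form of the Poisson matching lemma [12].

**Lemma 8.** $\mathbb E\,\mathrm{rk}_y(\pi(x))\le2e^{\beta d(x,y)}Z_y/Z_x$.

*Proof.* Condition on $\pi(x)=c$ and on the minimum value $\tau=E_ce^{\beta d(x,c)}$, whose mean is $1/Z_x$. Every other $E_{c'}$ is now an $\mathrm{Exp}(1)$ variable plus a nonnegative shift. The vertex $c'$ precedes $c$ at $y$ only if
$$E_{c'}\le\tau e^{\beta d(x,y)}e^{-\beta d(y,c')}.$$
The probability of this is at most the right-hand side. So the expected rank is at most $1+e^{\beta d(x,y)}Z_y/Z_x$. The second term is at least $1$ by the triangle inequality. ∎

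### 5.2 The data structure

Put $L=\lceil400N\rceil$ and $M=\lceil\sqrt k\rceil+1$. For each power $D$ of $1+1/k$ in $[1,2nW]$, put $\eta=3.65\ln N/(DM)$. Draw $O(\log n)$ independent rankings of each rate $\eta,2\eta,\dots,(M-1)\eta$, and store their top-$L$ lists at all vertices.

Call $(c,c')$ *cheap for* $(v,v')$ if $\mathrm{rk}_v(c)\,\mathrm{rk}'_{v'}(c')\le L$ for some two rankings, possibly equal. There are $\tilde O(L)$ such pairs. For all equal or adjacent vertices $v,v'$ and all pairs cheap for them, record the length of the walk $c\leadsto v\to v'\leadsto c'$. Let $H(c,c')$ be the smallest recorded length.

A query returns the minimum of

* $d(s,c)+H(c,c')+d(c',t)$, over pairs cheap for $(s,t)$, and
* $d(s,c)+d(c,t)$, over vertices $c$ listed at both $s$ and $t$.

The time bounds follow, and every answer is the length of a walk.

### 5.3 An interval lemma

**Lemma 9.** For $p=1,2$, let $F_p$ and $R_p$ be nonnegative measures on $[0,1]$ whose sum is $\lambda_p$ times Lebesgue measure. Suppose $0<\lambda_1\le\lambda_2$ and $\lambda_1+\lambda_2\le7.3$. Then one of the following holds.

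* **(a)** Some $x$ satisfies $R_1[0,x]\le1$ and $F_1[x,1]\le1$.
* **(b)** For some $(p,q)\in\{(1,2),(2,1),(2,2)\}$ and some $x\le z\le y$,
$$R_p[0,x]+F_q[y,1]\le1\qquad\text{and}\qquad F_p[x,z]+R_q[z,y]\le1.$$

*Proof.* Suppose both fail. The statement is invariant under reflecting $[0,1]$ and exchanging $F$ with $R$. Write $(p,q;x,z,y)$ for a choice in (b).

If $F_2[0,1]\le2$, then $(2,2;0,z,z)$ works with $z$ a median of $F_2$. So $F_2[0,1]>2$, and likewise $R_2[0,1]>2$. Thus $\lambda_2>4$, $\lambda_1<3.3$, and $\theta:=\lambda_1/\lambda_2<0.825$.

Since (a) fails at $0$ and at $1$, both $F_1$ and $R_1$ have mass greater than $1$. By symmetry, assume $F_1[0,1]=2-\mu$ with $0<\mu<1$. Choose points $a,a',b,b'$ with
$$F_1[0,a]=F_1[a',1]=R_1[0,b]=R_1[b',1]=1.$$
Since (a) fails at $b$, we have $b<a'<a$.

The failure of $(1,2;0,a,a)$ gives $F_2[a,1]>1$. The failure of $(1,2;b,a,1)$ gives $R_2[a,1]>F_1[0,b]$. Adding these,
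$$\lambda_2(1-a)>1+F_1[0,b]=\lambda_1b.\tag{9}$$

*Case 1: $R_1[0,1]<2$.* Then $b'<b$. Inequality (9) says that $1-a>\theta b$, and its reflection says that $b'>\theta(1-a')$. Hence
$$4-\lambda_1=F_1[a',a]+R_1[b',b]\le\lambda_1(a-a'+b-b')<\lambda_1(1-\theta)(b+1-a')\le\lambda_1(1-\theta).$$
Since $\lambda_1\le7.3\theta/(1+\theta)$, this gives $7.3\theta^2-10.6\theta+4<0$. That is impossible, because the discriminant is negative.

*Case 2: $R_1[0,1]\ge2$.* Then $\mu\ge4-\lambda_1$. Put $x=\mu/\lambda_2$, so that $x\le1/\lambda_1\le b$. Put $u=F_1[0,x]\le\theta\mu$.

We have $R_2[0,x]+F_1[a,1]\le1$, so the failure of $(2,1;x,x,a)$ gives $R_1[x,a]>1$. Thus $\lambda_1a>2+\theta\mu-u$. By (9), $\lambda_1(1-a)>\theta(1+u)$. Adding these,
$$\lambda_1>2+\theta+\theta^2\mu\ge2+\theta+\theta^2(4-\lambda_1).$$
Together with $\lambda_1\le7.3\theta/(1+\theta)$, this gives
$$3.3\theta^3-5\theta^2+4.3\theta-2>0.$$
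This cubic is increasing and is negative at $\theta=0.825$, a contradiction. ∎

### 5.4 The stretch

Fix $s\ne t$ at distance $d$, and take the scale $D$ with $d\le D\le(1+1/k)d$.

**Choosing two rates.** Put $\Delta_j=\ln Z_s((j-1)\eta)-\ln Z_s(j\eta)$. These numbers are nonnegative, and they are nonincreasing because $\ln Z_s$ is convex. Their sum is at most $\ln n$. So some $1\le j\le M/2$ satisfies
$$\Delta_j+\Delta_{M-j}\le\frac{2\ln n}{M-1}.$$

Fix a shortest $s$–$t$ path. For any point $x$ on it and a ranking of rate $i\eta$,
$$\mathbb E\,e^{\eta d(x,\pi(x))}=\frac{Z_x((i-1)\eta)}{Z_x(i\eta)}\le e^{\Delta_i+2M\eta d}.$$
By Markov's inequality, except with probability $e^{-3}<1/20$,
$$d(x,\pi(x))\le\rho_i:=(\Delta_i+3)/\eta+2Md.$$
Our choice of $j$ gives $\rho_{M-j}\le\rho_j$ and
$$d+2(\rho_j+\rho_{M-j})\le\Bigl(\frac{4k}{3.65}+O(\sqrt k)\Bigr)d.\tag{10}$$

**Applying Lemma 9.** Parametrize the path by $[0,1]$ at constant speed. For the rates $\beta_1=j\eta$ and $\beta_2=(M-j)\eta$, and for $x\le y$, define
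$$F_p[x,y]=\log_N\frac{e^{\beta_pd(x,y)}Z_y(\beta_p)}{Z_x(\beta_p)},\qquad R_p[x,y]=\log_N\frac{e^{\beta_pd(x,y)}Z_x(\beta_p)}{Z_y(\beta_p)}.$$
These are nonnegative and additive, with $\lambda_p=2\beta_pd/\ln N$. Since $\lambda_1+\lambda_2=7.3d/D\le7.3$, Lemma 9 applies.

In case (b), take $c=\pi(x)$ at rate $\beta_p$ and $c'=\pi(y)$ at rate $\beta_q$. Consider the ranks of $c$ at $s$ and $z$, and of $c'$ at $z$ and $t$. Each exceeds ten times its bound in Lemma 8 with probability at most $1/10$. So with probability at least $1/2$, both radius bounds hold and
$$\mathrm{rk}_s(c)\,\mathrm{rk}'_t(c')\le L,\qquad\mathrm{rk}_z(c)\,\mathrm{rk}'_z(c')\le L.$$

The shortest paths from $z$ to $c$ and to $c'$ pass through endpoints $v$ and $v'$ of an edge containing $z$, possibly with $v=v'$. Ranks do not increase along these paths, so $(c,c')$ is cheap for $(v,v')$. Hence $H(c,c')\le d(c,z)+d(z,c')$. The pair is also cheap for $(s,t)$, so the query returns at most $d+2d(x,c)+2d(y,c')$.

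In case (a), with probability at least $1/2$, the vertex $\pi(x)$ at rate $\beta_1$ is listed at both $s$ and $t$ and lies within $\rho_j$ of $x$.

In either case the answer is bounded by (10). The $O(\log n)$ repetitions make this hold for all pairs with high probability. Since $4/3.65<1.096$, Theorem 3 follows. ∎
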